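# A power saving in Hua's inequality for cubes, and new bounds for Weyl sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that the equation $x_1^3+x_2^3+x_3^3=y_1^3+y_2^3+y_3^3$ has $O(N^{27/8+\varepsilon})$ solutions in positive integers up to $N$. This improves the exponent $7/2$ given by Hua's lemma of 1938. We obtain a power-saving error term for sums of eight cubes, and new bounds for the number of variables in the asymptotic formula in Waring's problem. For example, thirteen fourth powers suffice. We also improve the pointwise bound for Weyl sums in degree five and above, asymptotically doubling the saving $1/(k(k-1))$.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$ and $S_k(\alpha)=\sum_{1\le x\le N}e(\alpha x^k)$. Define

$$\mathfrak N(X,Y)=\{\xi\in\mathbb R/\mathbb Z:\ \|q\xi\|\le 1/Y\text{ for some integer }1\le q\le X\}.$$

Put $\mathfrak M(Q)=\mathfrak N(Q,N^k/Q)$, and let $\mathfrak m(Q)$ be its complement. The minor arcs are $\mathfrak m=\mathfrak m(N/4)$. They contain every $\alpha$ such that

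$$|\alpha-a/q|\le q^{-2},\qquad (a,q)=1, \tag{1.1}$$

for some $q$ with $N\le q\le N^{k-1}$.

### Cubes

Weyl's inequality gives $S_3(\alpha)\ll N^{3/4+\varepsilon}$ on $\mathfrak m$. Heath-Brown [8] used the $q$-analogue of van der Corput's method to replace $3/4$ by $5/7$ for quadratic irrational $\alpha$, assuming the $abc$-conjecture.

In the circle method such bounds are used to estimate mean values. The mean value counterpart of the exponent $3/4$ is the bound $N^{7/2+\varepsilon}$ for the sixth moment of $S_3$, which follows from Hua's lemma [12]. To my knowledge it has been improved unconditionally only by factors $N^{o(1)}$; see Vaughan [13] and Boklan [1]. Hooley [10] and Heath-Brown [7] obtained $N^{3+\varepsilon}$ under unproved hypotheses on Hasse–Weil $L$-functions. Smaller exponents, such as Vaughan's $13/4$ [14], are known when the variables are restricted to smooth numbers.

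**Theorem 1.** *For every $\varepsilon>0$,*

$$\int_0^1|S_3(\alpha)|^6\,d\alpha\ll N^{27/8+\varepsilon}.$$

If Heath-Brown's exponent $5/7$ held on all of $\mathfrak m$, combining it with the fourth moment would give only $24/7$. Theorem 1 is what the pointwise exponent $11/16$ would give.

### Waring's problem

Put $K=k(k+1)$. Wooley's translation argument [17] and the main conjecture in Vinogradov's mean value theorem [3, 18, 19] give $\int_{\mathfrak m}|S_k|^K\ll N^{k^2-1+\varepsilon}$.

**Theorem 2.** *Let $\kappa=4/3$ if $k=3$, and $\kappa=3/2$ if $k\ge4$. Then*

$$\int_{\mathfrak m}|S_k(\alpha)|^{K}\,d\alpha\ll N^{k^2-\kappa+\varepsilon}.$$

Let $R_{s,k}(n)$ count the representations of $n$ as a sum of $s$ positive $k$th powers, and let $\mathfrak S_{s,k}(n)$ be the usual singular series. Put

$$\mathcal E_{s,k}(n)=R_{s,k}(n)-\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}\,\mathfrak S_{s,k}(n)\,n^{s/k-1}.$$

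Let $\widetilde G(k)$ be the least $s_0$ such that $\mathcal E_{s,k}(n)=o(n^{s/k-1})$ for all $s\ge s_0$. Vaughan [13] proved $\widetilde G(3)\le8$. The error terms for eight cubes in [13] and [1] save only a power of $\log n$.

**Theorem 3.** *(a) We have $\mathcal E_{8,3}(n)\ll n^{5/3-7/108+\varepsilon}$.*

*(b) Let $k\ge4$, $1\le j<k$ and $u_j=\min(2^j,j(j+1))$. If*

$$s>\frac{2(k-j)K+3u_j}{2(k-j)+3}, \tag{1.2}$$

*then $\mathcal E_{s,k}(n)\ll n^{s/k-1-\delta}$ for some $\delta>0$. In particular, $\widetilde G(k)\le k^2-2k+O(\sqrt k)$.*

The previous bound, due to Bourgain [2] and Wooley [19, §14], is $k^2-k+O(\sqrt k)$. For small $k$ the upper bounds for $\widetilde G(k)$ compare as follows.

| $k$ | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|
| Previous | 15 | 23 | 34 | 47 | 61 | 78 | 97 |
| Theorem 3 | 13 | 21 | 31 | 43 | 57 | 73 | 92 |

The recent linear bound of Chow and Dietmann [5] concerns the existence of representations, rather than the asymptotic formula for $R_{s,k}(n)$.

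### Pointwise bounds

For a general polynomial of degree $k$ with leading coefficient in $\mathfrak m$, the known saving in the exponent is $\max(2^{1-k},1/(k(k-1)))$. See [2], and [11] for a recent account.

**Theorem 4.** *Let $f$ be a real polynomial of degree $k\ge3$ with leading coefficient $\alpha\in\mathfrak m$. Then*

$$\sum_{n\le N}e(f(n))\ll N^{1-\sigma_k+\varepsilon},\qquad \sigma_k=\frac{2k-1}{k(k+1)^2}.$$

This improves the known saving for every $k\ge6$, and $\sigma_k\sim2/k^2$. For $f(x)=\alpha x^6$ with $q$ close to $N^3$, Heath-Brown's saving $1/24$ [6] remains stronger. In degree five we improve Weyl's original exponent $15/16$.

**Theorem 5.** *Let $f$ be a real quintic polynomial whose leading coefficient $\alpha$ satisfies (1.1) with $N^2\le q\le N^3$. Then*

$$\sum_{n\le N}e(f(n))\ll N^{15/16+\varepsilon}\Big(\frac{N^2}{q}+\frac q{N^3}\Big)^{1/144}.$$

*In particular, the sum is $O_{\alpha,\varepsilon}(N^{15/16-1/288+\varepsilon})$ for every real algebraic irrational $\alpha$.*

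We do not improve the pointwise exponents in degrees three and four, for which see [8, 9]. Nor do we obtain the asymptotic formula for seven cubes.

### The method

In [8] the differencing modulus divides the denominator of an approximation to $\alpha$, and this forces $\alpha$ to be special. We instead use moduli that need not divide that denominator, and average over them.

In Theorem 1 the modulus becomes a fourth variable in a quadratic form. We count the zeros of this form by adapting the slicing method of Browning and Heath-Brown [4]. In the other theorems we average over all the substitutions $x=ml+r$, where the usual argument uses only translations. Shifts by a product $ml$ go back to Vinogradov and Korobov. The proof of Theorem 2 extends Wooley's argument [17].

Throughout, $N$ is large and the value of $\varepsilon$ may change from line to line. Implied constants may depend on $k,s,\varepsilon$ and on a small fixed $\eta>0$. The symbol $\mathbb E$ denotes an average.

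## 2. Proof of Theorem 1

In this section $N$ is an integer, $S=S_3$, and

$$M=N^{3/8},\qquad L=N/M=N^{5/8}.$$

Let $\mathcal P$ be the set of primes $p\equiv2\pmod 3$ in $(M,2M]$. We use two known results.

**Lemma 2.1** (Estermann; see [16, Lemma 3.5]). *If $a,b,c$ are nonzero integers, then $ax^2+by^2=c$ has $O(|abcZ|^\varepsilon)$ solutions with $1\le x,y\le Z$.*

**Lemma 2.2** (Browning and Heath-Brown). *Let $\Gamma$ be a symmetric integer $3\times3$ matrix of determinant $\Delta\ne0$. Let $D$ be the greatest common divisor of its $2\times2$ minors. An ellipsoid of volume $V$ centred at the origin contains*

$$\ll|\Delta|^\varepsilon\big(1+V^{1/3}D^{1/2}|\Delta|^{-1/3}\big)$$

*primitive vectors $\mathbf y\in\mathbb Z^3$ with $\mathbf y^T\Gamma\mathbf y=0$.*

This is the combination of Lemmas 2.4–2.6 of [4]. By Lemma 2.6 there, the zeros lie on $O(|\Delta|^\varepsilon)$ lattices $\Lambda$ with $\det\Lambda\gg|\Delta|D^{-3/2}$. By Lemmas 2.4 and 2.5, each lattice contributes $O(1+(V/\det\Lambda)^{1/3})$.

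### 2.1. Differencing

For $p\in\mathcal P$ put

$$F_p(\alpha)=\sum_{\substack{1\le x,y\le N,\ x\ne y\\ x\equiv y\ (\mathrm{mod}\ p)}}e\big(\alpha(x^3-y^3)\big).$$

This function is real and has period $1/p$. Cubing is a bijection modulo $p$, so

$$\frac1p\sum_{b=1}^{p}|S(\alpha+b/p)|^2=N+F_p(\alpha). \tag{2.1}$$

If $|S(\alpha)|^2>2pN$, then (2.1) gives $F_p(\alpha)\ge|S(\alpha)|^2/(2p)$. Hence, for every $\alpha$,

$$|S|^6\le 2pN|S|^4+4p^2F_p^2|S|^2.$$

By periodicity and (2.1),

$$\int_0^1F_p^2|S|^2=N\int_0^1F_p^2+\int_0^1F_p^3.$$

The divisor bound gives $\int_0^1|S|^4\ll N^{2+\varepsilon}$ and $\int_0^1 F_p^2\ll N^{2+\varepsilon}/p$. Therefore

$$\int_0^1|S|^6\ll MN^{3+\varepsilon}+M^2\int_0^1F_p^3. \tag{2.2}$$

The last integral counts the solutions of $\sum_{i=1}^3(x_i^3-y_i^3)=0$ with $x_i-y_i=ph_i\ne0$. With $z_i=x_i+y_i$ we have $4(x_i^3-y_i^3)=ph_i(3z_i^2+p^2h_i^2)$. Define

$$\Phi_{\mathbf h}(\mathbf z,w)=3(h_1z_1^2+h_2z_2^2+h_3z_3^2)+Hw^2,\qquad H=h_1^3+h_2^3+h_3^3.$$

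Let $\mathcal T$ be the number of solutions of

$$\Phi_{\mathbf h}(\mathbf z,p)=0,\qquad 0<|h_i|\le L,\quad 1\le z_i\le2N,\quad p\in\mathcal P.$$

Averaging (2.2) over the $\gg M/\log M$ primes in $\mathcal P$ gives

$$\int_0^1|S|^6\ll MN^\varepsilon(N^3+\mathcal T).$$

It therefore suffices to prove

$$\mathcal T\ll N^{3+\varepsilon}. \tag{2.3}$$

### 2.2. Two degenerate cases

Fix $\mathbf h$ and $1\le w\le 2M$, and let $1\le Z\le2N$. Then $\Phi_{\mathbf h}(\mathbf z,w)=0$ has $O(ZN^\varepsilon)$ solutions with $1\le z_i\le Z$. Indeed, Lemma 2.1 applies for every $z_3$ with $3h_3z_3^2+Hw^2\ne0$. There is at most one other $z_3$, and for it $z_1$ determines $z_2$.

If $p$ divides every $z_i$, then $\Phi_{\mathbf h}(\mathbf z/p,1)=0$ and $z_i/p\le 2L$. Such solutions contribute $\ll L^4MN^\varepsilon=N^{23/8+\varepsilon}$ to $\mathcal T$.

Next put $A=27h_1h_2h_3$, so that $\det\Phi_{\mathbf h}=AH$. We count the $\mathbf h$ for which $AH$ is a square, possibly zero. Only $O(L^2)$ triples have $H=0$ or $h_2+h_3=0$. For the others, put $n=3h_2h_3(h_2^3+h_3^3)\ne0$. A prime dividing $h_1$ but not $n$ does not divide $H$, so it divides $h_1$ to an even power. Hence $h_1=\pm uv^2$ with $u\mid n$. There are thus $O(L^{5/2+\varepsilon})$ such triples, and they contribute $\ll L^{5/2}MN^{1+\varepsilon}=N^{47/16+\varepsilon}$.

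From now on we may assume that $(\mathbf z,p)$ is primitive and that $AH$ is not a square.

### 2.3. Slicing into conics

By the pigeonhole principle there is a nonzero $\mathbf c\in\mathbb Z^3$ with $|\mathbf c|:=\max|c_i|\le p^{1/3}$ and $p\mid\mathbf c\cdot\mathbf z$. Since $p$ is prime, we may take $\mathbf c$ primitive. So $(\mathbf z,p)$ lies on one of the lattices

$$\Lambda=\{(\mathbf z,w)\in\mathbb Z^4:\mathbf c\cdot\mathbf z=tw\},\qquad |\mathbf c|\le C:=(2M)^{1/3},\quad |t|\le T:=6N^{3/4}.$$

The number of triples $(\mathbf h,\mathbf c,t)$ is

$$\ll L^3C^3T\ll N^3. \tag{2.4}$$

We shall show that on average each triple accounts for $O(N^\varepsilon)$ solutions.

Choose a basis $\mathbf e_1,\mathbf e_2,\mathbf e_3$ of $\mathbb Z^3$ with $\mathbf c\cdot\mathbf e_1=\mathbf c\cdot\mathbf e_2=0$ and $\mathbf c\cdot\mathbf e_3=1$. Then $(\mathbf e_1,0),(\mathbf e_2,0),(t\mathbf e_3,1)$ is a basis of $\Lambda$. In these bases, the matrices of $3\sum h_iz_i^2$ and of $\Phi_{\mathbf h}|_\Lambda$ have the forms

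$$\begin{pmatrix}G&\mathbf v\\ \mathbf v^T&g\end{pmatrix}\qquad\text{and}\qquad\Gamma=\begin{pmatrix}G&t\mathbf v\\ t\mathbf v^T&t^2g+H\end{pmatrix}.$$

The first has determinant $A$. Since $\mathbf e_1\times\mathbf e_2=\pm\mathbf c$, the Cauchy–Binet formula gives

$$E:=\det G=9(h_2h_3c_1^2+h_1h_3c_2^2+h_1h_2c_3^2).$$

Consequently

$$\Delta:=\det\Gamma=At^2+HE.$$

Extend the basis of $\Lambda$ to a basis of $\mathbb Z^4$, and expand the determinant of $\Phi_{\mathbf h}$ along the new row and column. This gives

$$AH=u_0\Delta-\mathbf u^T\operatorname{adj}(\Gamma)\,\mathbf u \tag{2.5}$$

for some $u_0\in\mathbb Z$ and $\mathbf u\in\mathbb Z^3$.

Suppose first that $\Delta=0$. By (2.5), $\Gamma$ has rank two. A rational zero outside its kernel would span, together with the kernel, a rational totally isotropic plane for $\Phi_{\mathbf h}$. Then $\Phi_{\mathbf h}$ would be a sum of two hyperbolic planes, and $AH$ would be a square. So $\Lambda$ contains at most two primitive zeros, which is acceptable by (2.4).

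Now suppose that $\Delta\ne0$, and let $D$ be as in Lemma 2.2. Then $D^3$ divides $\det\operatorname{adj}(\Gamma)=\Delta^2$. Also $D$ divides $E$ and $\Delta$, and hence $At^2$. By (2.5) it divides $AH$. Thus $D$ divides both $E$ and $A\cdot(t^2,H)$, and we obtain

$$D^{1/2}\le|\Delta|^{1/3},\qquad D^{1/2}\le(A,E)^{1/2}\,(t,H). \tag{2.6}$$

Our points lie in the ellipsoid $(z_1^2+z_2^2+z_3^2)/N^2+w^2/M^2\le16$. In the coordinates given by the basis of $\Lambda$, each section $w=\text{constant}$ has area $O(N^2/|\mathbf c|)$. The volume in these coordinates is therefore $O(MN^2/|\mathbf c|)$. Lemma 2.2 and (2.4) now give

$$\mathcal T\ll N^{3+\varepsilon}+N^{\varepsilon}(MN^2)^{1/3}\sum_{\mathbf c}|\mathbf c|^{-1/3}\sum_{\mathbf h}\Sigma(\mathbf h,\mathbf c), \tag{2.7}$$

where

$$\Sigma(\mathbf h,\mathbf c)=\sum_{|t|\le T,\ \Delta\ne0}D^{1/2}|\Delta|^{-1/3}.$$

### 2.4. Summing over the conics

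By (2.6), every term of $\Sigma(\mathbf h,\mathbf c)$ is at most 1. With $t_0=\max(0,-HE/A)^{1/2}$ we have $|\Delta|\ge|A|(|t|-t_0)^2$.

Fix $d\mid H$ and consider the $t$ with $(t,H)=d$. If $d>T$, there is at most one such $t$. If $d\le T$, then $O(1)$ of them satisfy $\big||t|-t_0\big|<d$. By (2.6) the rest contribute

$$\ll(A,E)^{1/2}|A|^{-1/3}\,d\sum_{1\le j\ll T/d}(jd)^{-2/3}\ll T^{1/3}(A,E)^{1/2}|A|^{-1/3}.$$

Summing over $d$ gives

$$\Sigma(\mathbf h,\mathbf c)\ll N^\varepsilon\big(1+T^{1/3}(A,E)^{1/2}|A|^{-1/3}\big). \tag{2.8}$$

Suppose that two coordinates of $\mathbf c$ are nonzero, say $c_2c_3\ne0$. Since $(A,E)\le27|h_1|(h_2,E)(h_3,E)$, we have

$$(A,E)^{1/2}\ll L^{1/2}\big((h_2,9h_1h_3c_2^2)+(h_3,9h_1h_2c_3^2)\big).$$

For $n\ne0$ one has $\sum_{1\le h\le L}(h,n)h^{-1/3}\ll|n|^\varepsilon L^{2/3}$. So (2.8) gives

$$\sum_{\mathbf h}\Sigma(\mathbf h,\mathbf c)\ll N^\varepsilon(L^3+T^{1/3}L^{5/2})\ll N^\varepsilon L^3.$$

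These $\mathbf c$ contribute to (2.7) an amount

$$\ll N^\varepsilon(MN^2)^{1/3}C^{8/3}L^3\ll N^{(19+8+45)/24+\varepsilon}=N^{3+\varepsilon}.$$

The remaining $\mathbf c$ are the six signed unit vectors. For these, $0<|E|\le9L^2$, so (2.8) gives $\sum_{\mathbf h}\Sigma(\mathbf h,\mathbf c)\ll N^\varepsilon T^{1/3}L^3$. Their contribution is $\ll N^{(19+6+45)/24+\varepsilon}$, which is smaller. This proves (2.3) and Theorem 1. ∎

## 3. Averaging over progressions

Let $1\le M\le N$ and $L=\lfloor N/M\rfloor$. For $\boldsymbol\beta\in(\mathbb R/\mathbb Z)^k$ put

$$\Psi(\boldsymbol\beta)=\frac1L\max_I\Big|\sum_{l\in I}e(\beta_1l+\dots+\beta_kl^k)\Big|,$$

where $I$ runs over the subintervals of $[1,L]$.

Given a polynomial $f$ of degree $k$, define $\boldsymbol\beta(f;m,r)$ by

$$f(ml+r)=f(r)+\sum_{j=1}^k\beta_jl^j.$$

If $1\le m\le M$, every integer $n\in[1,N]$ has exactly $L$ representations $n=ml+r$ with $1\le l\le L$, and each has $|r|\le N$. So for any interval $J\subseteq[1,N]$ and any residue $a$,

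$$\Big|\sum_{\substack{n\in J\\ n\equiv a\ (\mathrm{mod}\ m)}}e(f(n))\Big|\le\sum_{\substack{|r|\le N\\ r\equiv a\ (\mathrm{mod}\ m)}}\Psi(\boldsymbol\beta(f;m,r)). \tag{3.1}$$

Partition $(\mathbb R/\mathbb Z)^k$ into $L^{K/2}$ boxes $B$ with sides $L^{-1},\dots,L^{-k}$.

**Lemma 3.1.** *We have $\sum_B\sup_B\Psi^K\ll L^\varepsilon$. Consequently, let $(\boldsymbol\beta_x)_{x\in\mathcal X}$ be a finite family, and let $\mathcal C$ count the ordered pairs $(x,x')$ with $\boldsymbol\beta_x,\boldsymbol\beta_{x'}$ in the same box. Then*

$$\mathbb E_{x}\Psi(\boldsymbol\beta_x)\ll L^\varepsilon\big(\mathcal C/|\mathcal X|^2\big)^{1/K}. \tag{3.2}$$

*Proof.* Let $V(\boldsymbol\beta)=\sum_{l\le L}e(\beta_1l+\dots+\beta_kl^k)$. Vinogradov's mean value theorem [3, 18, 19] states that $\int|V|^K\ll L^{K/2+\varepsilon}$. By orthogonality,

$$L\Psi(\boldsymbol\beta)\le\int_0^1|V(\beta_1+\theta,\beta_2,\dots,\beta_k)|\min(L,\|\theta\|^{-1})\,d\theta.$$

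Minkowski's inequality therefore gives $\int\Psi^K\ll L^{-K/2+\varepsilon}$. Partial summation gives $\sup_B\Psi\ll\inf_B\Psi$, and the first assertion follows.

Let $\mu_B$ be the proportion of the family that lies in $B$. Since $\sum_B\mu_B=1$, Hölder's inequality gives

$$\sum_B\mu_B\sup_B\Psi\le\Big(\sum_B\sup_B\Psi^K\Big)^{1/K}\Big(\sum_B\mu_B^2\Big)^{1/K},$$

which yields (3.2). ∎

We shall use the following counting bound. If $X\ge1$ and $\xi\notin\mathfrak N(X,Y)$, then for every real $\theta$,

$$\#\{|n|\le X_1:\|n\xi-\theta\|\le\delta\}\ll(1+X_1/X)(1+\delta Y). \tag{3.3}$$

To see this, split the range of $n$ into intervals of length $X$ and the target arc into arcs of length $1/Y$. Each pair of pieces accounts for at most one $n$.

We also need many moduli $m$ for which $\alpha m^j$ is badly approximated. Fix a small $\eta>0$, and suppose that $M\ge N^{1/4}$. Put $\nu=\lceil2k/\eta\rceil$ and $P=M^{1/\nu}$, so that $P^k\le N^{\eta/2}$. Let $\mathcal M$ be the set of products of $\nu$ distinct primes from $(P/2,P]$. Every $m\in\mathcal M$ satisfies $M\ll m\le M$, and $|\mathcal M|\gg M(\log N)^{-\nu}$.

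**Lemma 3.2.** *Let $1\le j\le k$, $1\le X\le N^2$ and $Y\ge XN^\eta$. If $\alpha\notin\mathfrak N(X,YM^j)$, then $\alpha m^j\notin\mathfrak N(X,2^{\nu j}Y)$ for at least half of the $m\in\mathcal M$.*

*Proof.* Put $Y_i=YM^j(P/2)^{-ij}$ for $0\le i\le\nu$. Then $Y_i\ge Y$ and $Y_\nu=2^{\nu j}Y$. Suppose that $i<\nu$ and $\xi\notin\mathfrak N(X,Y_i)$. Call a prime $p\in(P/2,P]$ *bad* if $\xi p^j\in\mathfrak N(X,Y_{i+1})$. We claim that there are $O(1)$ bad primes.

For each bad $p$ choose $q_p\le X$ and $a_p$ with $|q_pp^j\xi-a_p|\le1/Y_{i+1}$. Any two bad primes $p,p'$ satisfy

$$|a_pq_{p'}p'^j-a_{p'}q_pp^j|\le2XP^j/Y<1.$$

So all the fractions $a_p/(q_pp^j)$ equal one reduced fraction $a/q$, with $q\le XP^j$. If a bad $p$ did not divide $q$, then $q$ would divide $q_p$. This would give $q\le X$ and

$$|q\xi-a|\le p^{-j}/Y_{i+1}\le1/Y_i,$$

contrary to assumption. Hence every bad prime divides $q$. Since $q\le N^3$ and $P\ge N^{1/(4\nu)}$, the claim follows.

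Apply the claim successively to $\xi=\alpha(p_1\cdots p_i)^j$ for $i=0,\dots,\nu-1$. It shows that all but a proportion $o(1)$ of the tuples $(p_1,\dots,p_\nu)$ give a suitable $m$. ∎

Finally we recall the standard major arc approximation [15, Theorems 4.1 and 4.2]. Let $(a,q)=1$, $\alpha=a/q+\beta$ and $Z=q(1+N^k|\beta|)$. Put

$$S^*=\frac1q\sum_{x=1}^qe(ax^k/q)\int_0^Ne(\beta y^k)\,dy.$$

Then

$$S_k(\alpha)=S^*+O(Z^{1/2+\varepsilon}),\qquad S^*\ll NZ^{-1/k}. \tag{3.4}$$

## 4. Proof of Theorem 2

Write $S=S_k$, and take

$$M=N^{\kappa-1},\qquad X=N^{\kappa-\eta},\qquad Y=N^\eta(N/M)^{k-1}.$$

The choice of $\kappa$ ensures that

$$M\ll L,\qquad M^2\ll L^{k-2},\qquad Y\ge XN^\eta,\qquad YM^{k-2}=N^k/X.$$

On $\mathfrak m\cap\mathfrak M(X)$ we may apply (3.4) with $N/4<Z\le2N^\kappa$. Since $\kappa/2\le1-1/k$, this gives $S\ll N^{1-1/k+\varepsilon}$. The set has measure $O(N^{2\kappa-k})$, so it contributes

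$$\ll N^{k^2+2\kappa-k-1+\varepsilon}\le N^{k^2-\kappa+\varepsilon},$$

because $3\kappa\le k+1$. It remains to treat $\mathfrak m(X)$.

For $m\in\mathcal M$, let

$$\mathcal G_m=\{\alpha:\ \alpha m^{k-2}\notin\mathfrak N(X,2^{\nu(k-2)}Y)\}.$$

This set has period $1/m$. By Lemma 3.2,

$$\int_{\mathfrak m(X)}|S|^K\le\frac2{|\mathcal M|}\sum_{m\in\mathcal M}\int_{\mathcal G_m\cap[0,1/m)}\sum_{b=1}^m|S(\alpha+b/m)|^K\,d\alpha. \tag{4.1}$$

For $f(x)=\alpha x^k$, write $\boldsymbol\beta(\alpha,m,r)$ for $\boldsymbol\beta(f;m,r)$. Its coordinates are

$$\beta_j=\binom kj\alpha m^jr^{k-j}\qquad(1\le j\le k),$$

so it too has period $1/m$ in $\alpha$. Below, $r$ runs over $|r|\le N$, we put $d=(m,r)$, and $\Psi$ means $\Psi(\boldsymbol\beta(\alpha,m,r))$.

For each pair $(m,r)$, the point $\boldsymbol\beta(\alpha,m,r)$ traces a closed line in the torus as $\alpha$ varies. We shall show that these lines rarely share a box.

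**Step 1: passing to progressions.** Let $S^{(a)}$ be the part of $S$ with $x\equiv a\pmod m$. The map $a\mapsto a^k$ is at most $k^\nu$-to-one modulo $m$. Orthogonality, (3.1) and Cauchy's inequality give

$$\sum_{b=1}^m|S(\alpha+b/m)|^2\ll m\sum_{a=1}^m|S^{(a)}(\alpha)|^2\ll N^2\,\mathbb E_r\Psi^2.$$

Hence

$$\sum_{b=1}^m|S(\alpha+b/m)|^K\ll N^K(\mathbb E_r\Psi^2)^{K/2}. \tag{4.2}$$

**Step 2: the part of one line in one box.** We claim that, for every box $B$,

$$\operatorname{meas}\{\alpha\in[0,1/m):\boldsymbol\beta(\alpha,m,r)\in B\}\ll d^{k-1}N^{-k}. \tag{4.3}$$

Let $\theta$ be the difference of two values $\alpha\in\mathbb R/\mathbb Z$ with $\boldsymbol\beta(\alpha,m,r)\in B$. The $k$th coordinate gives $\theta=b/m^k+O(N^{-k})$ for some $b$ modulo $m^k$. The $(k-i)$th coordinate then gives

$$\Big\|\binom ki\frac{br^i}{m^i}\Big\|\ll L^{i-k}\ll\frac1m\qquad(1\le i\le k-1).$$

Since $m$ is squarefree, $(r^i,m)=d$. So once $b$ is known modulo $m^{i-1}$, the $i$th condition leaves $O(d)$ choices for $b$ modulo $m^i$. There are therefore $O(d^{k-1}m)$ choices for $b$ modulo $m^k$. The set of $\alpha\in\mathbb R/\mathbb Z$ in question thus has measure $O(d^{k-1}mN^{-k})$, and periodicity gives (4.3).

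**Step 3: the number of lines through one box.** Let $n_B$ be the number of pairs $(m',r')$, with $m'\in\mathcal M$ and $|r'|\le N$, such that $\boldsymbol\beta(\alpha',m',r')\in B$ for some $\alpha'$.

Put $\xi=\alpha m^{k-2}$. Let $W=W(\alpha,m,r)\ge1$ count the integers $n$ with

$$|n|\le C_0NM,\qquad\|mn\xi\|\le C_0ML^{1-k},\qquad\|rn\xi\|\le C_0ML^{2-k}, \tag{4.4}$$

where $C_0$ is a sufficiently large constant. We claim that

$$\boldsymbol\beta(\alpha,m,r)\in B\quad\Longrightarrow\quad n_B\ll d\,W(\alpha,m,r). \tag{4.5}$$

Suppose that $\boldsymbol\beta=\boldsymbol\beta(\alpha,m,r)$ and $\boldsymbol\beta'=\boldsymbol\beta(\alpha',m',r')$ both lie in $B$. For $1\le j<k$ we have

$$(k-j)m'\beta_j-(j+1)r'\beta_{j+1}=k\binom{k-1}j\alpha m^jr^{k-1-j}(m'r-r'm).$$

The left side vanishes if $\boldsymbol\beta$ is replaced by $\boldsymbol\beta'$. So the right side is within $O(ML^{-j}+NL^{-j-1})=O(ML^{-j})$ of an integer. Taking $j=k-1$ and $j=k-2$, we see that $n=k(k-1)(m'r-r'm)$ satisfies (4.4).

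A given $n$ determines $m'$ modulo $m/d$, and $m'$ then determines $r'$. Each $n$ therefore arises from $O(d)$ pairs, which proves (4.5).

Put $w=d^kW$. By (4.3) and (4.5), each of the $n_B$ lines meeting $B$ contributes $O(N^{-k}/n_B)$ to the following sum. Hence

$$\sum_{m\in\mathcal M}\sum_r\int_0^{1/m}\frac{\mathbf 1_B(\boldsymbol\beta(\alpha,m,r))}{w(\alpha,m,r)}\,d\alpha\ll N^{-k}. \tag{4.6}$$

**Step 4: the weight is small on average.** Let $\alpha\in\mathcal G_m$. The second condition in (4.4) gives

$$\|n\xi-b/m\|\ll L^{1-k}$$

for some $b$ modulo $m$. By (3.3), each $b$ arises from $O(N^{2\eta})$ values of $n$. The third condition then gives

$$\|br/m\|\ll ML^{2-k}\ll1/m,$$

so $br\equiv c\pmod m$ for some $c=O(1)$. For each $c$, this congruence has at most $2^\nu m$ solutions $(b,r)$ modulo $m$. Therefore $\mathbb E_rW\ll N^{2\eta}$. We also have $\mathbb E_rd\ll1$, since $m$ has $2^\nu$ divisors.

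Put $\rho=K/2-1$, and note that $\rho\ge k+1$. Two applications of Hölder's inequality give

$$(\mathbb E_r\Psi^2)^{K/2}\le\big(\mathbb E_rw^{1/\rho}\big)^\rho\,\mathbb E_r\frac{\Psi^K}w\le(\mathbb E_rd)^k(\mathbb E_rW)\,\mathbb E_r\frac{\Psi^K}w\ll N^{2\eta}\,\mathbb E_r\frac{\Psi^K}w.$$

Insert this in (4.2) and (4.1), and sort the points by box. By (4.6) and Lemma 3.1,

$$\int_{\mathfrak m(X)}|S|^K\ll\frac{N^{K+2\eta}}{|\mathcal M|\,N}\,N^{-k}\sum_B\sup_B\Psi^K\ll N^{k^2-\kappa+3\eta}.$$

Since $\eta$ is arbitrary, Theorem 2 follows. ∎

## 5. Proof of Theorem 3

Take $N=n^{1/k}$, so that $R_{s,k}(n)=\int_0^1S_k(\alpha)^se(-n\alpha)\,d\alpha$. In both parts $s\ge2k+1$, since the right side of (1.2) exceeds $2K/5\ge2k$.

**Major arcs.** The arcs making up $\mathfrak M(N/4)$ are disjoint. The pairs $(a/q,\beta)$ with $Z\le Z_0$ have total measure $O(Z_0^2N^{-k})$. By (3.4) and dyadic summation in $Z$, replacing $S_k$ by $S^*$ on $\mathfrak M(N/4)$ costs

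$$\ll N^{s-k-1+\varepsilon}\big(1+N^{5/2-(s-1)/k}\big).$$

Extending to all $a/q$ and all $\beta\in\mathbb R$ costs a further $O(N^{s-k+2-s/k})$, and produces the classical main term. Both errors save a power of $N$. For $(k,s)=(3,8)$ they are $O(N^{13/3})$.

**Minor arcs in (a).** By Hölder's inequality and Theorems 1 and 2,

$$\int_{\mathfrak m}|S_3|^8\le\Big(\int_0^1|S_3|^6\Big)^{2/3}\Big(\int_{\mathfrak m}|S_3|^{12}\Big)^{1/3}\ll N^{9/4+23/9+\varepsilon}=N^{5-7/36+\varepsilon}.$$

This proves (a).

**Minor arcs in (b).** We have $\int_0^1|S_k|^{u_j}\ll N^{u_j-j+\varepsilon}$. For $u_j=2^j$ this is Hua's lemma [15, Lemma 2.5]. For $u_j=j(j+1)$ see [2, Theorem 10] and [19, §14].

By the trivial bound for $S_k$ we may assume that $s\le K$. Hölder's inequality and Theorem 2 give

$$\int_{\mathfrak m}|S_k|^s\ll N^{s-k-\omega+\varepsilon},\qquad\omega=\frac{\frac32(s-u_j)-(k-j)(K-s)}{K-u_j}.$$

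Condition (1.2) says precisely that $\omega>0$.

The table follows on taking $j=3$ for $4\le k\le6$, and $j=4$ for $7\le k\le10$. For large $k$, take $j=k-i$ with $i=\lfloor\sqrt k\rfloor$. The right side of (1.2) is then at most

$$K-\frac{3i(2k+1-i)}{2i+3}=k^2-2k+O(\sqrt k).\qquad ∎$$

## 6. Pointwise bounds

### Proof of Theorem 4

Take

$$M=N^{(k-2)/(k+1)},\qquad U=NM,\qquad X=UN^{-\eta},\qquad Y=UN^\eta.$$

Then $L^{k-1}\asymp UM$, $YM^{k-1}=N^k/X$ and $U^{1/K}=N^{\sigma_k}$.

We shall choose a set $\mathcal M'$ of $\gg MN^{-\eta}$ moduli $m\le M$. Consider the family of points $\boldsymbol\beta(f;m,r)$ with $m\in\mathcal M'$ and $|r|\le N$. Summing (3.1) over $a$ and averaging over $m$ gives

$$\sum_{n\le N}e(f(n))\ll N\,\mathbb E_{m,r}\Psi(\boldsymbol\beta(f;m,r)).$$

By (3.2), it suffices to show that $\mathcal C\ll UN^{3\eta}$.

Let $\gamma$ be the coefficient of $x^{k-1}$ in $f$. If $(m,r)$ and $(m',r')$ give points in the same box, then

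$$\|\alpha(m^k-m'^k)\|\le L^{-k}, \tag{6.1}$$

$$\|m^{k-1}(k\alpha r+\gamma)-m'^{k-1}(k\alpha r'+\gamma)\|\le L^{1-k}. \tag{6.2}$$

**Case 1: $\alpha\in\mathfrak m(X)$.** Let $\mathcal M'$ consist of the moduli supplied by Lemma 3.2 with $j=k-1$. Fix $m,m'$ satisfying (6.1). Let $(u,u')$ be the difference of two solutions $(r,r')$ of (6.2). Then

$$\|k\alpha(m^{k-1}u-m'^{k-1}u')\|\le2L^{1-k}.$$

Multiply by $m'$, and subtract $ku'$ times the expression in (6.1). This gives

$$\|k\alpha m^{k-1}(m'u-mu')\|\ll ML^{1-k}+NL^{-k}\ll1/U.$$

Since $m'u-mu'\ll U$, the bound (3.3) shows that $m'u-mu'$ takes $O(N^{2\eta})$ values. Each value arises from $O(L\cdot(m,m'))$ pairs $(u,u')$. Hence

$$\mathcal C\ll N^{2\eta}L\sum_{m,m'\le M}(m,m')\ll UN^{3\eta}.$$

**Case 2: $\alpha\in\mathfrak m\cap\mathfrak M(X)$.** Write $\alpha=a/q+\beta$ with $(a,q)=1$ and

$$N/4<Z=q(1+N^k|\beta|)\le2X.$$

Let $\mathcal M'$ be the set of primes in $(M/2,M]$ that do not divide $q$.

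We have $q(|\beta|M^k+L^{-k})\ll XL^{-k}=o(1)$. So (6.1) forces $q\mid m^k-m'^k$ and $|\beta(m^k-m'^k)|\le L^{-k}$. The latter, with the trivial bound $|m-m'|\le M$, gives $|m-m'|\ll Mq/Z\ll q$. A unit modulo $q$ has $O(q^\varepsilon)$ $k$th roots. Thus there are $O(N^\varepsilon)$ choices of $m'$ for each $m$.

Now fix $m,m',r$, and let $u$ be the difference of two values of $r'$ satisfying (6.2). Then $\|k\alpha m'^{k-1}u\|\le2L^{1-k}$. Here

$$q(|\beta|M^{k-1}N+L^{1-k})\ll XL^{1-k}=o(1).$$

As before, it follows that $q\mid ku$ and $|u|\ll Nq/Z\ll q$. So there are $O(1)$ choices of $r'$, and $\mathcal C\ll UN^\varepsilon$. ∎

### Proof of Theorem 5

Two Weyl differencing steps [15, Lemma 2.3] give

$$\Big|\sum_{n\le N}e(f(n))\Big|^4\ll N^3+N\sum_{0<|h_1|,|h_2|<N}\Big|\sum_{n\in J(\mathbf h)}e(f_{\mathbf h}(n))\Big|.$$

Here $J(\mathbf h)\subseteq[1,N]$ is an interval, and $f_{\mathbf h}$ is a cubic polynomial with leading coefficient $20\alpha h_1h_2$.

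Apply Section 3 in degree three, so that $K=12$, with

$$M^3=\min(q/N^2,\ N^3/q).$$

Then $1\le M\le N^{1/6}$ and $N^2M^3\le q\ll L^3$. Use the family of all points $\boldsymbol\beta(f_{\mathbf h};m,r)$ with $1\le m\le M$ and $|r|\le N$. It has $\asymp N^3M$ members.

By (1.1) we have $\alpha\notin\mathfrak N(q/2,3q)$. The third coordinate of each point is $20\alpha h_1h_2m^3$, and $0<|h_1h_2m^3|\le q$. By (3.3) and the divisor bound, each box contains points from only $O(N^\varepsilon)$ triples $(h_1,h_2,m)$.

By Cauchy's inequality, $\mathcal C$ is therefore at most $O(N^\varepsilon)$ times the number of pairs in a common box that also have the same triple. For such a pair, the second coordinate gives

$$\|60\alpha h_1h_2m^2(r-r')\|\le L^{-2}.$$

There are $O(N^3M)$ pairs with $r=r'$. By (3.3) and the divisor bound, the number with $r\ne r'$ is

$$\ll N^{1+\varepsilon}(1+N^3M^2/q)(1+q/L^2)\ll N^{2+\varepsilon}M^4\ll N^{3+\varepsilon}M.$$

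So $\mathcal C\ll N^{3+\varepsilon}M$. Now (3.1) and (3.2) give

$$\Big|\sum_{n\le N}e(f(n))\Big|^4\ll N^3+N^{4+\varepsilon}(N^3M)^{-1/12}.$$

Hence the sum is $O(N^{15/16+\varepsilon}M^{-1/48})$, which is the stated bound. If $\alpha$ is an algebraic irrational, the theorems of Dirichlet and Roth supply an approximation (1.1) with $N^{5/2-\varepsilon}\ll_\alpha q\le N^{5/2}$. The last assertion follows. ∎
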